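# Unitarity and irreducibility of local theta lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(H,G)$ be a type I dual pair over a local field of characteristic zero, with $H$ no larger than $G$. We prove that the theta lift of an irreducible unitary representation $\pi$ of $H$ is unitary or zero whenever the standard $L$-factor of $\pi$ has no pole on an explicit real half-line $[\kappa,\infty)$. This implies J.-S. Li's 1990 positivity conjecture for these pairs. We also prove that the big theta lift of any irreducible $\pi$ is irreducible or zero when the $L$-factor is finite at $\kappa$. In that case we obtain a nonvanishing criterion and a character formula.

## 1. Introduction

Let $F$ be a local field of characteristic zero. Let $D$ be $F$, a quadratic extension of $F$, or the quaternion division algebra over $F$. Put $d=2$ in the last case and $d=1$ otherwise.

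Let $W$ and $V$ be nondegenerate $\epsilon$-Hermitian and $(-\epsilon)$-Hermitian spaces over $D$, of dimensions $n$ and $m$, with isometry groups $H$ and $G$. A symplectic group is replaced by its metaplectic cover when its partner is odd orthogonal. Put $\eta=1,-1,0$ according as $H$ is a form of a symplectic, orthogonal or general linear group, and set
$$s_0=\tfrac12\bigl(d(m-n)-\eta\bigr),\qquad \kappa=s_0+\tfrac12 .$$
**We assume throughout that $s_0\ge0$.** Thus $H$ is the smaller member, or the pair has equal rank ($s_0=0$).

Let $(\omega,S)$ be the smooth oscillator representation. For irreducible $\pi$, let $\Theta(\pi)$ and $\theta(\pi)$ be its big and small theta lifts to $G$. Let $L(s,\pi)$ be its standard $L$-factor, twisted by the splitting character as in §2. Put
$$c_{x,y}(h)=\langle y,\omega(h)x\rangle,\qquad \pi(c_{x,y})=\int_H c_{x,y}(h)\,\pi(h)\,dh .$$
Call $\pi$ **regular** if $L(s,\pi)$ is finite at $s=\kappa$. The integral is then defined by analytic continuation (§3). For regular unitary $\pi$, **Li's form** on $\bar S\otimes\pi$ is
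$$B_\pi(x\otimes v,\,y\otimes w)=\langle\pi(c_{x,y})v,w\rangle .$$

**Theorem A.** *Let $\pi$ be irreducible and unitary, and suppose that $L(s,\pi)$ has no pole on the real half-line $[\kappa,\infty)$. Then $B_\pi\ge0$, and $\theta(\pi)$ is unitary or zero.*

**Theorem B.** *Let $\pi$ be irreducible and regular, not necessarily unitary.*

1. *$\Theta(\pi)$ is irreducible or zero.*
2. *$\theta(\pi)\neq0$ if and only if $\pi(c_{x,y})\ne0$ for some $x,y\in S$.*
3. *For every $f\in C_c^\infty(G)$ that is finite under a maximal compact subgroup, there is a function $f^H$ on $H$, independent of $\pi$, with $\operatorname{tr}\theta(\pi)(f)=\operatorname{tr}\pi(f^H)$.*

**Corollary C (Li's conjecture for $s_0\ge 0$).** *Let $\pi$ be irreducible and unitary, and suppose that the integrals defining $B_\pi$ converge absolutely. Then $B_\pi\ge0$. If $B_\pi\neq0$, the completed quotient by its radical is the irreducible unitary representation $\theta(\pi)^\vee$.*

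### Previous results

*Unitarity.* Li proved preservation of unitarity in the stable range [L1], and conjectured in [L2] that his form is positive whenever it converges. The tempered case follows from [HLS]. Over archimedean fields, He [He] and Barbasch–Ma–Sun–Zhu [BMSZ] proved positivity under growth conditions which, roughly, bound every Langlands exponent by $\kappa$. Chai [Ch] recently proved the remaining parts of the conjecture, but not positivity, for $p$-adic unitary and symplectic–even orthogonal pairs. For $p$-adic representations of Arthur type, many lifts are unitary by work on the Adams conjecture [Mo, BH].

Theorem A assumes neither convergence nor Arthur type. Over a $p$-adic field it restricts only the Langlands exponents attached to untwisted Steinberg representations. The half-line cannot in general be shortened (§8).

*Big theta lifts.* Irreducibility was known:

- for unitary representations in the stable range [LM, CZ];
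- for $p$-adic tempered representations in almost equal rank [GI], and of the smaller member of a symplectic–even orthogonal pair [Ha];
- for $p$-adic representations whose cuspidal support avoids the exponents $\pm\kappa$, apart from one exceptional size difference [CZ].

For type II pairs there are criteria in terms of $L$-factors [FSX, C+].

*Nonvanishing and characters.* Theorem B(2) proves Conjecture 11.5 of Gan–Qiu–Takeda [GQT] for regular $\pi$, including at the real places that they left open. Mesland and Şengün [MS] proved the character identity, which Gan had announced, for $p$-adic tempered representations in equal rank and for an ideal of test functions.

We do not treat integration over the strictly larger member of a pair.

### Method

In [MS, GMS], $S$ is completed to a Hilbert module over $C^*_r(H)$. We show that every test function on $G$ acts on this module as a sum of rank-one operators (§4). This identity continues analytically off the tempered dual (§5). It makes theta lifting exact, with constant multiplicities in families (§6). We then follow signatures along deformations to the tempered dual, by the method of Vogan [Vo] and Barbasch–Moy [BM] (§7).

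## 2. Conventions and quoted results

Representations other than oscillator representations are smooth of finite length, and genuine for metaplectic groups. Over archimedean fields they are Casselman–Wallach representations, and all maps are continuous. Over $p$-adic fields, completed tensor products are algebraic and the series below are finite sums.

Fix good maximal compact subgroups $K\subset H$ and $K_G\subset G$. Let $\mathcal C(H)$ be Harish-Chandra's Schwartz algebra, $\Xi$ his spherical function, and $\sigma(h)=1+\log\|h\|$. For $a\in GL_k(D)$, let $|a|$ be the normalized absolute value of its reduced norm. We use the Langlands classification and Harish-Chandra's harmonic analysis freely. For disconnected and metaplectic groups see [AB, BJ, Cl, LW, MW].

**The mixed model.** Let $Q=MN$ stabilize an isotropic $k$-dimensional subspace of $W$, so that $M=GL_k(D)\times H_0$. Then $S=\mathcal S(V^k)\,\widehat\otimes\, S_0$. The groups $N$ and $H_0$ act pointwise on functions $V^k\to S_0$, and
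$$\omega(a)\phi=\chi(a)|a|^{dm/2}R(a)\phi,\qquad R(a)\phi(v)=\phi(va). \tag{2.1}$$
Here $\chi$ is a unitary character, genuine in the metaplectic case. We absorb it into normalized induction by writing $\Sigma\rtimes\tau=\operatorname{Ind}_Q^H(\chi\Sigma\otimes\tau)$.

**$L$-factors.** For unitary discrete series $\delta_j$, tempered $\tau$ and $\nu\in\mathbb C^r$, put
$$I_\nu=\delta_1|\cdot|^{\nu_1}\times\dots\times\delta_r|\cdot|^{\nu_r}\rtimes\tau,\qquad L_\nu(s)=\prod_jL(s+\nu_j,\delta_j)\,L(s-\nu_j,\delta_j^\vee).$$
The factors are those of Godement–Jacquet [GJ]. Local $L$-factors have no zeros, and tempered ones have no poles in $\operatorname{Re}s>0$.

An irreducible $\pi$ is the Langlands quotient of some $I_\nu$ with $\nu_1\ge\dots\ge\nu_r>0$, and then $L(s,\pi)=L(s,\tau)L_\nu(s)$. It also embeds in a *costandard* module, which has exponents $-\nu_j$ and the same product $L_\nu(s)$.

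**(Q1) Howe duality** [Ho, Ku, Wa, GT, GSu]. The representation $\Theta(\pi)$ has finite length. If nonzero, it has a unique irreducible quotient $\theta(\pi)$.

**(Q2) Doubling** [LR, Y2]. Let $\mathcal I(s)$ be the Siegel degenerate principal series of the isometry group $H^\square$ of $W\oplus W^-$, or of its cover. Restriction to $H\times1$ identifies it with a space of functions on $H$. For the appropriate inducing character, $c_{x,y}\in\mathcal I(s_0)$, continuously in $x$ and $y$. For $\operatorname{Re}s>-\frac12$, the space $\mathcal I(s)$ embeds continuously in $\mathcal C(H)$.

There is a bounded positive function $\Delta$ on $H$ with $\Delta^z\mathcal I(s)=\mathcal I(s+z)$. Taking a geometric mean, we arrange that $\Delta(h^{-1})=\Delta(h)$.

**(Q3) Zeta integrals** [Y2, Ga]. For $c\in\mathcal I(s_0)$ and irreducible $\pi$, the integral
$$Z(s,c,\pi)=\int_Hc(h)\Delta(h)^{s-s_0}\pi(h)\,dh$$
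converges for large $\operatorname{Re}s$ and continues meromorphically. If $L(s+\frac12,\pi)$ has a pole at a point with $\operatorname{Re}s\ge0$, then so does some $K$-finite coefficient of some $Z(s,c,\pi)$.

**(Q4) Coinvariants.** The space $\mathbb S=S\widehat\otimes\bar S$ is the oscillator representation of the pair $(H,G^\square)$, where $G^\square$ is attached to $V\oplus V^-$. Since $s_0\ge0$, its Hausdorff space of $H$-coinvariants $\mathcal R$ is an irreducible representation of $G^\square$.

For $p$-adic fields see [GI, §7] and [Y1]. For archimedean fields this is [LM, Theorem A], because $(H,G^\square)$ is in the stable range. The one exception is $(O_{2k+1},Mp_{2k})$. There $\mathcal R$ embeds in a unitarily induced representation [KR1], so it is irreducible by (Q1).

## 3. Continuation in families

Realize all the $I_\nu$ on one Hilbert space $\mathcal H$ of functions on $K$.

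**Lemma 3.1.** *The function $Z(s,c,I_\nu)/L_\nu(s+\frac12)$ extends holomorphically to $\{\operatorname{Re}s>-\frac12\}\times\mathbb C^r$, with values in bounded operators on $\mathcal H$. It is continuous in $c$, locally uniformly in $(s,\nu)$.*

*Proof.* We follow the multiplicativity computation of [LR]. Let $Q=MN$ be the inducing parabolic. For $\varphi\in\mathcal C(H)$ put
$$\varphi^Q(k,k')(l)=\delta_Q(l)^{1/2}\int_N\varphi(k^{-1}luk')\,du\qquad(k,k'\in K,\ l\in M). \tag{3.1}$$
Take $\varphi=c\Delta^{s-s_0}$. For large $\operatorname{Re}s$, the operator $Z(s,c,I_\nu)$ has an integral kernel on $K\times K$, obtained by integrating $\varphi^Q(k,k')$ against the inducing representation.

The integral (3.1) converges for $\operatorname{Re}s>-\frac12$. By [LR, §4] it is the restriction of a section of the degenerate principal series at $s$ of the doubled Levi subgroup. In the $H_0$ variable it is a Schwartz function, so it acts boundedly on $\tau$. In a $GL_k(D)$ variable such a section has the form
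$$a\mapsto\chi(a)^{-1}|a|^{s+dk/2}\int_{GL_k(D)}\Phi(ta,t)|t|^{2s+dk}dt,$$
where $\Phi\in C_c^\infty(M_{k\times 2k}(D))$ is the section multiplied by a fixed cutoff. Its integral against $\chi\delta_j|\cdot|^{\nu_j}$ is
$$\iint\Phi(A,B)\,|B|^{s-\nu_j+dk/2}\delta_j(B)^{-1}\,|A|^{s+\nu_j+dk/2}\delta_j(A)\,dA\,dB .$$
This is a double Godement–Jacquet integral, and it becomes entire after division by the corresponding two $L$-factors.

Over archimedean fields the continuation holds in operator norm and continuously in $\Phi$. Indeed, $\delta_j$ is finite-dimensional unless the group is $GL_2(\mathbb R)$, and there the Capelli identity shifts the exponents into the range of norm convergence. ∎

Let $\mathcal U$ be the set of $\nu$ with $L_\nu(\kappa)$ finite. It is open and connected, and it contains the imaginary parameters. For $\nu\in\mathcal U$ define $I_\nu(c)=Z(s_0,c,I_\nu)$.

By continuation in $s$, these operators preserve subrepresentations. They therefore define operators $\Pi(c)$ on every subquotient $\Pi$, and these depend only on $\Pi$. Lemma 3.1 and (Q3) give the following.

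**Corollary 3.2.** *If $L_\nu$ is finite at a real point $s\geq\frac12$, then so is $L(\cdot,\pi')$ for every irreducible constituent $\pi'$ of $I_\nu$.*

For $x\in S$ and $v\in\Pi$ define $T_{x,v}(y)=\Pi(c_{x,y})v$. Then
$$T_{x,v}\in\operatorname{Hom}_H(S,\Pi),\qquad T_{\omega(h)x,\Pi(h)v}=T_{x,v}. \tag{3.2}$$
These identities hold for imaginary $\nu$ by absolute convergence, and hence on $\mathcal U$ by continuation. If $b$ is an invariant Hermitian form on $\Pi$, the symmetry of $\Delta$ gives
$$b(\Pi(c_{x,y})v,w)=b(v,\Pi(c_{y,x})w). \tag{3.3}$$

## 4. Test functions as sums of rank-one operators

In equal rank, the next identity is closely related to the compatibility of inner products in [MS], which comes from [GI].

**Proposition 4.1.** *For each $f\in C_c^\infty(G)$ there is an absolutely convergent series $\Phi_f=\sum_ix_i\otimes\bar y_i\in\mathbb S$ such that*
$$\langle\omega(f)u,u'\rangle=\sum_i\int_Hc_{y_i,u}(h)\,\langle\omega(h)x_i,u'\rangle\,dh\qquad(u,u'\in S). \tag{4.1}$$

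*Proof.* Matrix coefficients of $\omega|_H$ are square integrable by (Q2). Hence
$$\beta(\Phi,\Psi)=\int_H\langle(\omega\otimes\bar\omega)(h)\Phi,\Psi\rangle\,dh$$
is a continuous $G^\square$-invariant form on $\mathbb S$, and it factors through $\mathcal R$. It is nonzero, since $\beta(x\otimes\bar x,x\otimes\bar x)=\|c_{x,x}\|_2^2$. By (Q4), it identifies $\mathcal R$ with its smooth Hermitian dual.

The trace functional $x\otimes\bar y\mapsto\langle x,y\rangle$ gives the Siegel–Weil map $\Psi\mapsto F_\Psi$ from $\mathcal R$ to the degenerate principal series $\mathcal I_G(-s_0)$ of $G^\square$. It satisfies $F_{u'\otimes\bar u}(g,1)=\langle\omega(g)u',u\rangle$. Its Hermitian adjoint is a surjection $p:\mathcal I_G(s_0)\to\mathcal R$ with
$$\beta(p(F'),\Psi)=\int_GF'(g,1)\overline{F_\Psi(g,1)}\,dg .$$

The group $G\times1$ has an open dense orbit on the Siegel flag variety. Sections compactly supported in this orbit are the test functions on $G$ (the genuine ones in the metaplectic case, where we may assume $f$ genuine). Take $F'(g,1)=f(g^{-1})$, let $\Phi_f$ lift $p(F')$, and put $\Psi=u'\otimes\bar u$. This gives (4.1). Every element of a projective tensor product of Fréchet spaces is the sum of an absolutely convergent series. ∎

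## 5. A reproducing formula

**Proposition 5.1.** *Let $\nu\in\mathcal U$ satisfy $\operatorname{Re}\nu_1\le\dots\le\operatorname{Re}\nu_r\le0$, and let $\tau$ be tempered and unitary, possibly reducible. For $f,x_i,y_i$ as in (4.1), every $T\in\operatorname{Hom}_H(S,I_\nu)$ satisfies*
$$T\circ\omega(f)=\sum_iT_{y_i,\,T(x_i)}\quad\text{pointwise on }S. \tag{5.1}$$

*Proof.* We use induction on $r$.

**Step 1: the tempered case $r=0$.** We want to replace $u'$ in (4.1) by a distribution. This requires a smoothing procedure with uniform bounds on $H$.

Use the mixed model of a maximal isotropic subspace, of dimension $q$. We have $H=KA^+C$ with $C$ compact. Here $A^+$ consists of the diagonal elements $a=(a_1,\dots,a_q)$ with $|a_1|\le\dots\le|a_q|\le1$, where the $a_i$ are positive reals or powers of a uniformizer of $F$. With $\rho_i=\frac12(d(n-2i+1)+\eta)$, there is an $N$ such that
$$\prod|a_i|^{\rho_i}\ll\Xi(a)\ll\sigma(a)^N\prod|a_i|^{\rho_i}.$$
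Since $s_0\ge0$, we have $\rho_i<dm/2$.

Let $\varepsilon\to0$ through positive reals or powers of the uniformizer. Define $b\in A^+$ by $b_i=a_i$ if $|a_i|\ge|\varepsilon|$, and $b_i=\varepsilon$ otherwise. We construct self-adjoint operators $P_\varepsilon$ that commute with $K$, map distributions into $S$, tend to the identity on $S$, and satisfy
$$P_\varepsilon\,\omega(a)=\prod_i|a_i/b_i|^{dm/2}\;\omega(b)\,A_{a,\varepsilon}. \tag{5.2}$$
Here the family $\{A_{a,\varepsilon}\}$ is equicontinuous on $S$. In the $p$-adic case this means that each set $\{A_{a,\varepsilon}x\}$ is bounded in a finite-dimensional space. We suppress the unitary scalars $\chi(a/b)$.

*Archimedean fields.* Let $P_\varepsilon=\exp(-\varepsilon^2\mathcal N)$, where $\mathcal N$ is the $K$-invariant harmonic oscillator adapted to the model. All operators in (5.2) are tensor products of operators in one real variable $t$. By Mehler's formula,
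$$P_\varepsilon=e^{-\alpha t^2/2}e^{\gamma\partial^2/2}e^{-\alpha t^2/2},\qquad\alpha=\tanh(\varepsilon^2/2),\quad\gamma=\sinh\varepsilon^2 .$$
Therefore
$$A_{a,\varepsilon}\phi=e^{-\alpha t^2/2b^2}\,e^{\gamma b^2\partial^2/2}\bigl(e^{-\alpha t^2/2b^2}\phi(ta/b)\bigr).$$
The numbers $\alpha/b^2$ and $\gamma b^2$ are bounded, which settles the case $a=b$. Otherwise $b=\varepsilon$. Then $\alpha/b^2$ is bounded below, and each derivative of $\phi(ta/b)$ is uniformly bounded. This gives equicontinuity.

*$p$-adic fields.* Let $P_\varepsilon$ be the average of the Heisenberg operators over $\varepsilon\Lambda$, where $\Lambda\subset V\otimes W$ is a $K$-stable lattice adapted to the model. On each factor $\mathcal S(V)$ it multiplies by $1_{\varepsilon^{-1}\Lambda_1}$ and averages over $\varepsilon\Lambda_2$, for fixed lattices $\Lambda_1,\Lambda_2$. Thus $A_{a,\varepsilon}\phi$ is the average over $b\varepsilon\Lambda_2$ of
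$$v\mapsto 1_{b\varepsilon^{-1}\Lambda_1}(v)\,\phi(va/b).$$
Either $a=b$ and $|b\varepsilon^{-1}|\ge1$, or $b=\varepsilon$ and $|a/b|\le1$. In both cases a fixed $\phi$ gives only finitely many functions. This proves (5.2).

Fix a $K$-finite $w\in\tau$, and define $\xi_\varepsilon\in S$ by $\langle x,\xi_\varepsilon\rangle=\langle TP_\varepsilon x,w\rangle$. By temperedness [CHH, Su], $|\langle T\omega(h)x,w\rangle|$ is at most $\Xi(h)$ times a continuous seminorm of $x$. Moreover,
$$\prod|a_i/b_i|^{dm/2}\,\Xi(b)\ll\sigma(a)^N\prod|a_i/b_i|^{dm/2-\rho_i}|a_i|^{\rho_i}\ll\sigma(a)^N\Xi(a).$$
By (5.2), there is a continuous seminorm $\mathsf q$, independent of $\varepsilon$, with
$$|\langle\omega(h)x,\xi_\varepsilon\rangle|\le\mathsf q(x)\,\Xi(h)\sigma(h)^N .$$
Put $u'=\xi_\varepsilon$ in (4.1). The functions $c_{y_i,u}$ lie in $\mathcal C(H)$, continuously in $y_i$. Dominated convergence gives
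$$\langle T\omega(f)u,w\rangle=\sum_i\int_Hc_{y_i,u}(h)\langle\tau(h)Tx_i,w\rangle\,dh,$$
which is (5.1).

**Step 2: deforming $T$.** Let $r>0$. The argument is a form of Kudla's induction principle [Ku, AB]. Write $I_\nu=\Sigma\rtimes\tau$, with $\Sigma$ a representation of $GL_k(D)$. By Frobenius reciprocity and (2.1), $T$ corresponds to an $N$-invariant, $H_0$-equivariant map $\ell:S\to\Sigma\widehat\otimes\tau$ satisfying
$$\ell(R(a)\phi)=|a|^{-s_0-dk/2}\,\Sigma(a)\ell(\phi). \tag{5.3}$$

Let $V^k_\circ$ be the set of linearly independent $k$-tuples. Its quotient by $GL_k(D)$ is compact. So we can choose $\zeta\in C_c^\infty(V^k_\circ)$ with $\int\zeta(va)\,da=1$ for all $v\in V^k_\circ$. Set
$$\ell_z(\phi)=\int_{GL_k(D)}|a|^{s_0+dk/2-z}\,\Sigma(a)^{-1}\,\ell\bigl(\zeta\cdot R(a)\phi\bigr)\,da .$$
The function $a\mapsto\ell(\zeta\cdot R(a)\phi)$ is a Schwartz function on $M_k(D)$, so this is a Godement–Jacquet integral. Its poles are among those of $\prod_jL(\kappa-\nu_j-z,\delta_j^\vee)$. It is therefore holomorphic on the half-plane $\operatorname{Re}(\nu_r+z)<\kappa$.

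Multiplication by $\zeta$ commutes with $N$ and $H_0$. A change of variables shows that $\ell_z$ satisfies (5.3) with $\Sigma|\cdot|^z$ in place of $\Sigma$. We obtain a holomorphic family
$$T_z\in\operatorname{Hom}_H(S,I_{\nu+(z,\dots,z)}).$$

On the line $\operatorname{Re}(\nu_r+z)=0$, the last factor can be absorbed into $\tau$. There $T_z$ satisfies (5.1) by induction, whenever the parameter lies in $\mathcal U$. This condition excludes only a discrete set of $z$, which does not contain $0$. By continuation, $T_0$ satisfies (5.1).

**Step 3: $T_0=T$.** If $\phi$ has compact support in $V_\circ^k$, then (5.3) gives
$$\ell_0(\phi)=\int\ell\bigl((R(a)^{-1}\zeta)\,\phi\bigr)\,da=\ell(\phi).$$
Suppose that $\ell-\ell_0\ne0$, and let $k'<k$ be the largest rank in its support. Fixing suitable vectors in $S_0$ and $\tau^\vee$, we get a $\Sigma$-valued distribution that satisfies (5.3) and is nonzero along the rank $k'$ stratum.

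Its top transversal derivative is a nonzero equivariant map on compactly supported sections of the $j$-th symmetric power of the conormal bundle, for some $j\ge0$. In the $p$-adic case $j=0$.

The stratum fibres over the Grassmannian of kernels $Y$, where $\dim Y=k-k'$. So this space of sections is induced, without normalization, from the stabilizer $P$ of $Y$. The unipotent radical of $P$ acts trivially on the inducing space. Let $t_Y$ act by a scalar $t\in F^\times$ on $Y$ and by $1$ on a complement, with $t>0$ in the archimedean case. It acts on the inducing space by $t^j$, and $\delta_P(t_Y)=|t_Y|^{dk'}$.

By Frobenius reciprocity, $\Sigma^\vee$ has a normalized exponent along $P$ whose value at $t_Y$ is
$$|t_Y|^{-s_0-d(k-k')/2}\,t^{-j}.$$
This is unbounded as $t\to0$. But $\Sigma^\vee$ is induced from the $\delta_i^\vee|\cdot|^{-\nu_i}$, with $\operatorname{Re}(-\nu_i)\ge0$. By Casselman's criterion for the $\delta_i^\vee$, all its normalized exponents are bounded on $t_Y$ as $t\to0$. This contradiction shows that $T_0=T$. ∎

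A regular irreducible $\pi$ embeds in its costandard module. Hence **(5.1) holds for every $T\in\operatorname{Hom}_H(S,\pi)$.**

## 6. Exactness and the proof of Theorem B

For a $K_G$-type $\mu$, let $S_\mu$ be the isotypic subspace and $e_\mu$ the projection onto it. Put
$$\mathcal T_\mu(\Pi)=\operatorname{Hom}_H(S_\mu,\Pi)\subset\operatorname{Hom}_H(S,\Pi).$$
This functor is left exact, and it is finite-dimensional by (Q1). For irreducible $\pi$, the sum $\bigoplus_\mu\mathcal T_\mu(\pi)$ is the $K_G$-finite part of $\Theta(\pi)^\vee$. If $x\in S_\mu$, then $T_{x,v}\in\mathcal T_\mu(\Pi)$.

**Proposition 6.1.** *Let $\Pi$ range over subquotients of the $I_\nu$ with $\nu\in\mathcal U$.*

1. *$\mathcal T_\mu(\Pi)$ is spanned by the $T_{x,v}$ with $x\in S_\mu$ and $v\in\Pi$.*
2. *$\mathcal T_\mu$ is exact on these representations.*
3. *$\dim\mathcal T_\mu(I_\nu)$ is independent of $\nu\in\mathcal U$.*

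*Proof.* Suppose first that $\Pi$ is irreducible. It is regular by Corollary 3.2. Let $f$ run through an approximate identity in (5.1), and compose with $e_\mu$. This shows that each $T\in\mathcal T_\mu(\Pi)$ lies in the pointwise closure of the span in (1). That span is finite-dimensional, hence closed.

In general, use induction on length. Given $0\to\Pi'\to\Pi\to\Pi''\to0$, the span in $\mathcal T_\mu(\Pi)$ contains $\mathcal T_\mu(\Pi')$ and maps onto $\mathcal T_\mu(\Pi'')$. With left exactness, this proves (1) and (2).

For (3), take two points $t_0,t_1$ in a disc in $\mathcal U$ lying on a complex line. By (1), a basis at $t_1$ extends to holomorphic families $T_{x_j,v_j}(t)$. If these are dependent at $t_0$, replace one of them by a linear combination that vanishes at $t_0$, divided by $t-t_0$. Each such step lowers the order of vanishing of a fixed nonzero minor, so the process ends.

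The resulting values at $t_0$ are independent, and they are equivariant by continuity. So the dimension at $t_0$ is at least the dimension at $t_1$. By symmetry the two are equal. ∎

**Proof of B(2).** This is immediate from Proposition 6.1(1). ∎

**Proof of B(3).** After applying projections, we may take all $x_i,y_i$ in a fixed finite sum of the $S_\mu$. Put
$$f^H=\sum_ic_{y_i,x_i}\in\mathcal I(s_0).$$
The transpose of $\Theta(\pi)(f)$ is $T\mapsto T\circ\omega(f)$. By (5.1), it is the sum of the composites $T\mapsto T(x_i)\mapsto T_{y_i,T(x_i)}$. Composing in the other order gives $\pi(c_{y_i,x_i})$. These operators have bounded ranks and summable norms. Hence $\operatorname{tr}\Theta(\pi)(f)=\operatorname{tr}\pi(f^H)$, and it remains to prove B(1). ∎

**Proof of B(1).** Assume $\Theta(\pi)\neq0$. Put $\mathcal M=\Theta(\pi)^\vee$ and $\mathcal M_0=\theta(\pi)^\vee\subset\mathcal M$.

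*Archimedean fields.* Let $\mu$ correspond, in the joint harmonics, to a $K$-type of lowest degree in $\pi$. The $\mu$-isotypic part generates $\Theta(\pi)$, and $\mu$ does not occur in the kernel of $\Theta(\pi)\to\theta(\pi)$ ([Ho]; see also [GW]). So the $\mu^\vee$-part of $\mathcal M$ lies in $\mathcal M_0$.

By (3.2) and Proposition 6.1(1), $\mathcal M$ is a quotient of the big theta lift of $\pi^\vee$ with respect to $\bar\omega$. That lift is generated by its $\mu^\vee$-part. Hence $\mathcal M=\mathcal M_0$.

*$p$-adic fields.* Suppose that $\mathcal M\ne\mathcal M_0$. By (3.2), the rule $x\otimes\bar y\mapsto(T\mapsto T_{y,T(x)})$ defines a $G\times G$-map
$$\mathcal R\to\mathcal M_0^\vee\otimes(\mathcal M/\mathcal M_0).$$
It is nonzero by Proposition 6.1(1), since a nonzero $T$ is surjective. By (5.1), it kills every $\Phi_f$. Its composite with the surjection $p$ of §4 therefore factors through $\mathcal I_G(s_0)/C_c^\infty(G)$.

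By the Kudla–Rallis filtration [KR2, GT, GSu], the first copy of $G$ acts on the graded pieces of this quotient by representations of the form $|\det_t|^{s_0+dt/2}\rtimes(\cdots)$, with $t\ge1$. As in §2, the splitting character is absorbed. So $\theta(\pi)=\mathcal M_0^\vee$ is a quotient of one of them. Second adjointness, passage to the smaller Levi subgroup, and Frobenius reciprocity give
$$\theta(\pi)\hookrightarrow|\cdot|^{u_1}\times\dots\times|\cdot|^{u_t}\rtimes\sigma',\qquad u_i=-s_0-\tfrac d2-d(t-i).$$

The Jacquet module of $\omega$ along the stabilizer of an isotropic line in $V$ has two pieces [Ku, GSu]. On one, $D^\times$ acts by $|\cdot|^{-s_0+d/2}$, which differs from every $|\cdot|^{u_i}$. The other is induced from $C_c^\infty(D^\times)\otimes\omega'$, where $\omega'$ belongs to the pair with a hyperbolic plane removed from each space. That pair has the same $s_0$. Applying this $t$ times, we find that a Jacquet module of $\pi$ has a constituent
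$$|\cdot|^{u_1}\otimes\dots\otimes|\cdot|^{u_t}\otimes\pi' .$$

The exponents $u_i$ are negative and strictly increasing. Apply the geometric lemma to the costandard module $I_\nu\supset\pi$, where all $\nu_j<0$. The sequence $(u_i)$ must be a shuffle of initial exponent strings of the $\delta_j|\cdot|^{\nu_j}$, of their conjugate duals, and of $\tau$. Strings of the last two kinds begin with a nonnegative exponent, so they do not contribute. Strings of the first kind decrease, so each contributes at most one term.

Hence $|\cdot|^{u_t}$ is the first term for some $\delta_j|\cdot|^{\nu_j}$. That representation is then a twisted Steinberg representation. Its $L$-factor is $\zeta_E(s+u_t+\frac{d-1}2)=\zeta_E(s-\kappa)$, where $E$ is the centre of $D$. This has a pole at $\kappa$, contradicting regularity. ∎

## 7. Proof of Theorem A

A *compact type* $\rho$ is an irreducible representation of $K$ if $F$ is archimedean, and of any compact open subgroup of $H$ otherwise. For $\Pi$ as in Proposition 6.1, put
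$$\mathbf m(\Pi)=(\dim\Pi[\rho])_\rho,\qquad\mathbf t(\Pi)=(\dim\mathcal T_\mu(\Pi))_\mu,\qquad[\Pi]=(\mathbf m(\Pi),\mathbf t(\Pi)).$$
The invariant $[\Pi]$ is additive, and $[I_\nu]$ is constant on $\mathcal U$.

### 7.1. Compact types determine theta multiplicities

**Lemma 7.1.** *If $X$ is a virtual tempered representation and $\mathbf m(X)=0$, then $\mathbf t(X)=0$.*

*Proof for archimedean fields.* An irreducible tempered representation has the form $I_\nu$, with $\nu$ imaginary and $I_0$ of real infinitesimal character [Kn, AB]. Since $[I_\nu]=[I_0]$, we may assume that all terms of $X$ have real infinitesimal character.

By Vogan's theory of lowest $K$-types, the $K$-characters of such irreducible tempered representations are linearly independent [Vo, AB]. For $O(W)$ this follows from the case of $SO(W)$ by Clifford theory, because the lowest $K$-type has multiplicity one. Hence $X=0$.

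*Proof for $p$-adic fields.* We adapt the abstract Selberg principle [BB]. Apply Proposition 4.1 to the test function that acts by $e_\mu$, taking $x_i,y_i\in S_\mu$. Setting $u'=\omega(h)y$ in (4.1) gives
$$c_{y,u}=\sum_jc_{y_j,u}*c_{y,x_j}\qquad(u\in S_\mu).$$
So the matrix $e=(c_{y_j,x_i})_{i,j}$ over $\mathcal C(H)$ is idempotent. Its diagonal sum is $f^H$. By Theorem B(3), the $\mu$-component of $\mathbf t(X)$ is
$$\int_H\operatorname{ch}_X(h)\,f^H(h)\,dh,$$
where $\operatorname{ch}_X$ is the character of $X$.

Every compact element lies in a compact open subgroup. Since $\mathbf m(X)=0$, the character vanishes at the compact regular elements. By the Weyl integration formula, it suffices to show that the orbital integral of $f^H$ vanishes at each noncompact regular semisimple element $\gamma$.

The eigenvalues of $\gamma$ of absolute value less than $1$ cut out an isotropic subspace $Y\neq0$. Its stabilizer $Q$ has a Levi subgroup $M$ that contains the centralizer of $\gamma$. The homomorphism $\lambda(l)=\log|\det_Yl|$ on $M$ satisfies $\lambda(\gamma)\neq0$.

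The map $\varphi\mapsto\varphi^Q$ of (3.1) is a homomorphism into the convolution algebra of $\mathcal C(M)$-valued kernels on $K\times K$. Hence $E=e^Q$ is idempotent. On matrices over this algebra, the orbital integral on $M$ defines a trace
$$\operatorname{Tr}A=\sum_i\int_KO^M_\gamma\bigl(A_{ii}(k,k)\bigr)\,dk .$$
By parabolic descent, $\operatorname{Tr}E$ is a nonzero multiple of $O_\gamma^H(f^H)$.

Multiplication by $\lambda$ is a derivation $\partial$, and $\operatorname{Tr}\partial E=\lambda(\gamma)\operatorname{Tr}E$. From $\partial E=E\,\partial E+(\partial E)E$ we get $E(\partial E)E=0$. Hence $\operatorname{Tr}\partial E=2\operatorname{Tr}(E(\partial E)E)=0$, and so $\operatorname{Tr}E=0$. ∎

### 7.2. Signatures

Let $b$ be a nondegenerate invariant Hermitian form on $\Pi$. By (3.3) and Proposition 6.1, the formula
$$B(T,T_{y,w})=b(T(y),w) \tag{7.1}$$
defines a nondegenerate Hermitian form on $\mathcal T_\mu(\Pi)$. Define $[\Pi,b]$ in the same way as $[\Pi]$, but with dimensions replaced by the signatures of $b$ and $B$. Signature means positive index minus negative index.

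By (7.1), $\mathcal T_\mu(\Pi')^\perp=\mathcal T_\mu(\Pi'^\perp)$ for every subrepresentation $\Pi'$. An irreducible $\Pi'$ is either nondegenerate or isotropic. In the first case it splits off. In the second, exactness shows that passing to $\Pi'^\perp/\Pi'$ leaves all signatures unchanged. Therefore:

> (∗) $[\Pi,b]$ is a sum of terms $[\pi',b']$, where the $\pi'$ are irreducible Hermitian constituents of $\Pi$.

**Lemma 7.2.** *If $\tau$ is tempered and $b$ is positive, then $[\tau,b]=[\tau]$.*

*Proof.* This is the known tempered positivity [HLS, MS]. For $v_i\in C_c(H)$,
$$\sum_{i,j}\langle c_{x_i,x_j}*v_i,v_j\rangle_{L^2(H)}=\Bigl\|\sum_i\int_H\overline{v_i(h)}\,\omega(h^{-1})x_i\,dh\Bigr\|^2\ge0 .$$
Since $\tau$ factors through $C_r^*(H)$, the same inequality holds for vectors $v_i\in\tau$. ∎

Let $I(t)=I_{t\nu}$ have parameters in $\mathcal U$ for real $t$ near $t_0$. Let $b_t$ be an analytic family of invariant Hermitian forms, given by intertwining operators and nondegenerate for $t\ne t_0$.

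Recall the Jantzen filtration $I(t_0)=\Pi^0\supset\Pi^1\supset\cdots$ [Vo, BM]. The $K$-finite vectors of $\Pi^k$ are the values $v(t_0)$ of analytic families with $b_t(\cdot,v(t))=O((t-t_0)^k)$. The limit of $(t-t_0)^{-k}b_t$ is a nondegenerate invariant form $b^k$ on $\operatorname{gr}^k=\Pi^k/\Pi^{k+1}$.

**Lemma 7.3.** *For $t\ne t_0$ close to $t_0$,*
$$[I(t),b_t]=\sum_k\operatorname{sgn}(t-t_0)^k\,[\operatorname{gr}^k,b^k].$$

*Proof.* By Proposition 6.1 we can choose $x_j\in S_\mu$ and $K$-finite $v_j\in\Pi^{k_j}$ such that, for each $k$, the $T_{x_j,v_j}$ with $k_j=k$ map to a basis of $\mathcal T_\mu(\operatorname{gr}^k)$. By exactness, together they form a basis of $\mathcal T_\mu(I(t_0))$.

Extend each $v_j$ to a family $v_j(t)$ as in the definition of the filtration. Since the dimension is constant, the $T_{x_j,v_j(t)}$ form a basis for nearby $t$. Their Gram matrix is
$$G_{ij}(t)=b_t\bigl(I(t)(c_{x_i,x_j})v_i(t),\,v_j(t)\bigr).$$
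It is Hermitian, so $G_{ij}(t)=O((t-t_0)^{\max(k_i,k_j)})$. Multiply the $j$-th basis vector by $|t-t_0|^{-k_j/2}$. As $t\to t_0$ from either side, the Gram matrix tends to a nondegenerate block diagonal matrix. Its $k$-th block is $\operatorname{sgn}(t-t_0)^k$ times the form (7.1) for $(\operatorname{gr}^k,b^k)$.

This proves the formula for the $\mu$-components. For the $\rho$-components, use the same argument with the projector onto $\rho$ in place of $I(t)(c_{x_i,x_j})$. ∎

### 7.3. Deformation to the tempered dual

Let $\mathscr P$ be the set of irreducible $\pi$ for which $L(s,\pi)$ has no pole on $[\kappa,\infty)$. Let $\Gamma$ be the group of all $[X]$ with $X$ a virtual tempered representation.

**Proposition 7.4.** *If $\pi\in\mathscr P$, then $[\pi]\in\Gamma$. If $b$ is a nonzero invariant Hermitian form on $\pi$, then also $[\pi,b]\in\Gamma$.*

*Proof.* For tempered $\pi$ this follows from Lemma 7.2. Otherwise, write $\pi$ as the Langlands quotient of $I_\nu$, and consider $I(t)=I_{t\nu}$ for $0\le t\le1$.

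Decreasing $t$ moves the poles of $L(s-t\nu_j,\delta_j^\vee)$ horizontally to the left. The other factors have no poles in $\operatorname{Re}s>0$. Hence $t\nu\in\mathcal U$, and by Corollary 3.2 all constituents of all the $I(t)$ lie in $\mathscr P$.

Call $\pi'$ a *successor* of $\pi$ if it is a constituent of some $I(t)$, with $0<t\le1$, other than the Langlands quotient. We check that chains of successors have bounded length.

Let $\Lambda(\pi)$ be the real part of the infinitesimal character or, in the $p$-adic case, of the exponent of the cuspidal support. For a Weyl-invariant Euclidean norm put
$$a(\pi)=\|\Lambda(\pi)\|^2-\|\nu\|^2=\|\Lambda(I(0))\|^2 .$$
These numbers form a closed discrete set in the archimedean case. In the $p$-adic case they form a finite set on each Bernstein component. A successor $\pi'$ in $I(t)$ has
$$\|\Lambda(\pi')\|^2=a(\pi)+t^2\|\nu\|^2\le\|\Lambda(\pi)\|^2 .$$
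Its Langlands exponent has norm less than $t\|\nu\|$ [BW, IV.4.13 and XI.2.13]. So along a chain, $a$ increases strictly and stays bounded. We may therefore assume the proposition for all successors of $\pi$.

Since $[I(1)]=[I(0)]\in\Gamma$, subtracting the other constituents of $I(1)$ gives $[\pi]\in\Gamma$.

Now suppose that $\pi$ is Hermitian. The long intertwining operators give an analytic family of invariant Hermitian forms $b_t$ on $I(t)$ for $t>0$ ([Kn, Ch. XVI], [BM]). The radical of $b_t$ is the kernel of the map onto the Langlands quotient, and we may assume that $b_1$ induces $b$. After multiplication by a power of $t$, the family is analytic at $0$. It degenerates at only finitely many points of $[0,1]$.

Consider $[I(t),b_t]$ modulo $\Gamma$ at the nondegenerate points. We apply Lemma 7.3 and (∗).

- It is locally constant.
- It is zero for small $t>0$, because all constituents of $I(0)$ are tempered.
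- It does not change across a degenerate point of $(0,1)$. The change involves only the $\operatorname{gr}^k$ with $k\geq1$, whose constituents are successors.
- For the same reason, it equals $[\pi,b]$ for $t$ slightly less than $1$.

Hence $[\pi,b]\in\Gamma$. ∎

**Proof of Theorem A.** Let $b$ be the positive form on $\pi$. By Proposition 7.4, $[\pi]-[\pi,b]=[X]$ for a virtual tempered $X$. Since $b$ is positive, $\mathbf m(X)=0$. Lemma 7.1 gives $\mathbf t(X)=0$.

So the signature of $B$ on each $\mathcal T_\mu(\pi)$ equals the dimension. Thus $B$ is a positive definite invariant form on the $K_G$-finite part of $\Theta(\pi)^\vee$, and $\theta(\pi)$ is unitary or zero. Li's form is the pullback of $B$ under $x\otimes v\mapsto T_{x,v}$. It is therefore nonnegative for $K_G$-finite $x$, and for all $x$ by continuity. ∎

## 8. Consequences and sharpness

**Proof of Corollary C.** It suffices to assume convergence for $K$-finite $v,w$ and for $x,y$ in a dense subspace of $S$. The corresponding sections $c_{x,y}$ have no common zero on $H^\square$, since their closed span is a nonzero invariant subspace. The Siegel flag variety is compact, so every $c\in\mathcal I(s_0)$ is dominated by a finite sum $\sum_i|c_{x_i,y_i}|$.

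Since $\Delta$ is bounded, the coefficients of $Z(s,c,\pi)$ converge and are locally bounded on $\operatorname{Re}s\ge s_0$. By (Q3), $L(s,\pi)$ has no pole on $[\kappa,\infty)$. By dominated convergence, Li's integral equals the continued value at $s_0$. Theorem A now gives positivity. Proposition 6.1 and Theorem B(1) identify the quotient by the radical with $\theta(\pi)^\vee$. ∎

**Corollary 8.1.** *For the $p$-adic equal rank pairs of [MS], let $\pi$ be irreducible with $\theta(\pi)\neq0$, and suppose that $L(s,\pi)$ has no pole on $[\frac12,\infty)$. Then $\pi$ is unitary if and only if $\theta(\pi)$ is unitary.*

*Proof.* In equal rank, theta lifting preserves the general linear part of the Langlands data ([GSa], [GI, Appendix C]). So Theorem A applies in both directions. ∎

**Sharpness.** Let $F$ be $p$-adic and let $(H,G)=(Mp_4,O_5)$, with $V$ split of trivial discriminant. Here $\kappa=\frac12$. Let $\omega^-$ be the odd Weil representation of $Mp_2$, whose lift to the split $SO_3$ is the Steinberg representation.

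For $0<x<\frac32$, the representation $\pi_x=|\cdot|^x\rtimes\omega^-$ is irreducible and unitary [HM]. The only positive real pole of $L(s,\pi_x)$ is at $s=x$. On $SO_5$, the lift $\theta(\pi_x)$ is the Langlands quotient of $|\cdot|^x\rtimes\mathrm{St}$ [GSa]. This is not unitary for $x>\frac12$ [ST]. So a single real pole arbitrarily close to $\kappa$, on its right, can destroy unitarity. In particular, regularity alone does not suffice in Theorem A.
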